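# Dense families of graphs contain two graphs whose symmetric difference is a clique

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every prime $p$, a set of positive density in the symmetric $n\times n$ matrices over $\mathbb F_p$ contains two matrices differing by $vv^T$ with $v\neq0$, once $n$ is large. The case $p=2$ settles the conjecture of Gowers and Alon that clique graph-codes have vanishing density. It also follows that the independence ratio of the Hermitian forms graph over a fixed field tends to zero.

## 1. Introduction

Let $d_{\mathcal K}(n)$ be the largest density of a family of graphs on $[n]$ in which no two distinct members have a clique as their symmetric difference. The conjecture that $d_{\mathcal K}(n)\to0$ comes from Gowers's 2009 discussion [6] of the first unknown case of the polynomial density Hales–Jewett conjecture. Alon [1] states it as open; see also [5].

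**Previous results.** Alon [1] solved the problem for families that are linear spaces, where the largest density is $2^{-\lfloor n/2\rfloor}$. For arbitrary families, vanishing density is known when the forbidden difference is a positive graph [4], which does not cover cliques. De Rancourt, Dodos and Tyros [5] proved uniformity properties of extremal graph-codes. For related work on the Hales–Jewett form, see [2, 14]. To my knowledge, the upper bounds known for $d_{\mathcal K}(n)$ were all positive constants. For the Hermitian forms graph over $\mathbb F_{q^2}$, Schmidt's linear programming bound [12, Theorem 2] on the independence ratio tends to $1/(q+1)$.

**New results.** Fix a prime $p$. Let $\mathbb F=\mathbb F_p$, and let $\mathrm{Sym}_n$ be the space of symmetric $n\times n$ matrices over $\mathbb F$.

**Theorem 1.** For every $\alpha>0$ and all sufficiently large $n$, every $S\subseteq\mathrm{Sym}_n$ of density at least $\alpha$ contains $A$ and $A+vv^T$ for some $A$ and some $v\ne0$.

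**Corollary 2.** $d_{\mathcal K}(n)\to0$, even if only cliques with an even number of vertices are forbidden.

*Proof.* Take $p=2$. Send $A\in\mathrm{Sym}_{n-1}$ to the graph with edge indicators $A_{ij}$ on $\{i,j\}$ for $i<j<n$, and $\sum_jA_{ij}$ on $\{i,n\}$. This is a linear bijection. It sends $vv^T$ to the clique on the support of $(v,\sum_i v_i)$, which has even size. ∎

**Corollary 3.** Over a fixed finite field, sets of symmetric or Hermitian $n\times n$ matrices with no rank-one difference have density $o(1)$.

*Proof.* Apply Theorem 1 in each coset of $\mathrm{Sym}_n(\mathbb F_p)$. ∎

We obtain no explicit rate. We also do not prove Gowers's stronger conjecture, in which one graph must contain the other.

**Method and credit.** Li, Hu, Feng and Ge [9] identify a family of quadratic exponential sums with the spectrum of a Cayley graph generated by rank-one matrices. They read off the value distribution of the sums from the graph. We work with a similar graph, whose eigenvalues are also quadratic exponential sums. The spectrum shows that a dense independent set correlates with a *weighted* quadratic exponential sum. We then determine the limiting value distribution of such sums, outside some structured cases, and use it to pass to sub-configurations on which the ranks of the relevant forms drop.

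Tiling by sub-configurations follows the spirit of [11]. The sets $\{Y=AX+u\}$ below are analogues of the zooms of [8]. Indexing moments by isotropic subspaces is an idea from [7]. Lemma 10 is a qualitative version of an inverse theorem known for $p=2$ [3].

**Quoted tools.** We use the method of moments, the Efron–Stein inequality, Lagrange multipliers for convex constraints, the finite Stone–von Neumann theorem, and the following two results. Here $\mathrm{En}(\Omega)$ counts the solutions of $z_1+z_2=z_3+z_4$ in $\Omega$.

* **(BSGR)** (Balog–Szemerédi–Gowers and Ruzsa; see [13].) Let $N$ be a power of $p$, and let $\Omega$ lie in an $\mathbb F$-space of size at least $N$. If $|\Omega|=O(N)$ and $\mathrm{En}(\Omega)\gg N^3$, then some affine subspace of size $N$ contains $\gg N$ points of $\Omega$.
* **(Warning)** [10, Theorem 6.11]. Any $t$ quadratic forms on an $\mathbb F$-space vanish simultaneously on at least a $p^{-2t}$ fraction of it.

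Throughout, $\chi(t)=e^{2\pi it/p}$. Asymptotic notation refers to $n\to\infty$, possibly along a subsequence, with all other dimensions fixed.

## 2. Charts, packings and two propositions

For a finite $\mathbb F$-space $F$, regard $F^n$ as columns with entries in $F$, on which matrices over $\mathbb F$ act. Say that $X\in F^n$ *spans* if its entries span $F$. If $M^TX$ spans, then so does $X$.

Put $\mathcal X_n=\mathcal X_n(F)=\mathrm{Sym}_n\times F^n$. A *$k$-chart* is $\tau=(x,M)$, where $x=(A,u)\in\mathcal X_n$ and $M$ is an $n\times k$ matrix of rank $k$. It defines a map
$$\tau:\mathcal X_k\to\mathcal X_n,\qquad \tau(B,\xi)=(A+MBM^T,\ u+M\xi).$$
A *$k$-packing* is a nonnegative measure $\mu$ on $k$-charts such that
$$\int\mathbb E_y\,h(\tau(y))\,d\mu(\tau)\le\mathbb E_x\,h(x)\quad\text{for all }h\ge0. \tag{1}$$
Its total mass $|\mu|$ is at most 1. We use four operations.

* *Discarding* charts from a packing leaves a packing.
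* Fixing $M$ and taking $x$ uniform gives a *parallel* packing, of mass 1.
* *Composition.* Given a $K$-packing and, for each of its charts, a $k$-packing of $\mathcal X_K$, the composite charts form a $k$-packing.
* *Lifting.* Let $u\mapsto\bar u$ be induced by a linear surjection $F\to\bar F$. Let $e\in\bar F$, with $e=0$ unless $p=2$. Put $\Pi(A,u)=(A,\bar u+\mathrm{diag}(A)e)$ and $\Pi(x,M)=(\Pi x,M)$. Over $\mathbb F_2$ we have $\mathrm{diag}(MBM^T)=M\,\mathrm{diag}(B)$, so in all cases $\Pi\circ\tau=(\Pi\tau)\circ\Pi$. Thus $\Pi$ respects composition and sends packings to packings. Conversely, a packing of $\mathcal X_n(\bar F)$ lifts to one of the same mass: choose each base point uniformly in its $\Pi$-fibre.

**Sets.** For $\Sigma\subseteq F^n\times F^n$, put $\|\Sigma\|^2=|\Sigma|/|F|^n$ and
$$\Sigma_\tau=\{(M^TX,\xi):(X,AX+u+M\xi)\in\Sigma\}\subseteq F^k\times F^k.$$
Let $\Sigma^*$ consist of the points of $\Sigma$ whose first coordinate spans, and write $\Sigma_\tau^*=(\Sigma_\tau)^*$.

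**Proposition 4.** Fix $F\ne0$, $k$, $C$ and $\varepsilon>0$. If $n$ is large and $\|\Sigma\|\le C$, there is a $k$-packing of mass at least $1-\varepsilon$ all of whose charts satisfy $\Sigma_\tau^*=\emptyset$.

**Weights.** Let $E\neq0$ carry a quadratic form $Q$ whose polar form $b(e,e')=Q(e+e')-Q(e)-Q(e')$ is nondegenerate. Extend $b$ to $E^n$ by summing over entries. For $\ell\in E^n$, put
$$Q_A(\ell)=\sum_iA_{ii}Q(\ell_i)+\sum_{i<j}A_{ij}b(\ell_i,\ell_j).$$
Its polar form is $b(A\ell,\ell')$. Also $Q_{vv^T}(\ell)=Q(v^T\ell)$, so $Q_{MBM^T}(\ell)=Q_B(M^T\ell)$ by linearity.

A *weight* is a function $c:E^n\to\mathbb C$, with $\|c\|^2=\sum|c(\ell)|^2$. Define
$$\phi_c(A,u)=\sum_\ell c(\ell)\chi\big(Q_A(\ell)+b(u,\ell)\big),\qquad
c_\tau(\lambda)=\sum_{\ell:\,M^T\ell=\lambda}c(\ell)\chi\big(Q_A(\ell)+b(u,\ell)\big).$$
Then $\mathbb E|\phi_c|^2=\|c\|^2$ and $\phi_c\circ\tau=\phi_{c_\tau}$. Let $c^*$ agree with $c$ on spanning $\ell$ and vanish elsewhere, and write $c_\tau^*=(c_\tau)^*$.

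**Proposition 5.** Fix $(E,Q)$, $k$ and $\varepsilon>0$. If $n$ is large and $\|c\|\le1$, there is a $k$-packing of $\mathcal X_n(E)$ of mass at least $1-\varepsilon$ all of whose charts satisfy $\|c_\tau^*\|\le\varepsilon$.

Whether $a$ is a set or a weight, $a_{\tau\tau'}=(a_\tau)_{\tau'}$, and $a_\tau^*$ depends only on $a^*$. Moreover, every packing satisfies
$$\int\|a_\tau\|^2d\mu\le\|a\|^2. \tag{2}$$
To see this, apply (1) to $\#\{X:(X,AX+u)\in\Sigma\}$ or to $|\phi_c|^2$.

## 3. Proposition 5 implies Theorem 1

The characters of $\mathrm{Sym}_n$ are $\chi(\langle A,\Phi\rangle)$, where $\Phi$ runs over the quadratic forms on $\mathbb F^n$ and $\langle vv^T,\Phi\rangle=\Phi(v)$. The *rank* of $\Phi$ is the least $r$ such that $\Phi=Q\circ L$, with $L:\mathbb F^n\to\mathbb F^r$ linear and $Q$ quadratic. Call the isometry class of this $Q$ the *type* of $\Phi$.

As in [9], the normalized eigenvalues of the Cayley graph generated by the $vv^T$ are the sums
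$$\mathrm{bias}(\Phi)=\mathbb E_v\chi(\Phi(v)).$$
If $Q$ has nondegenerate polar form, then $|\mathrm{bias}(\Phi)|=p^{-r/2}$. Otherwise, by minimality of $r$, a vector $e$ in the radical has $Q(e)\neq0$, and translating by $e$ shows that the bias is zero.

Call $S\subseteq\mathrm{Sym}_n$ *free* if it has no difference $vv^T$ with $v\neq0$. For $f=1_S$ of mean $\alpha$, put
$$\mathrm{tail}_s(f)=\sum_{\operatorname{rank}\Phi\ge s}|\hat f(\Phi)|^2,\qquad
\Psi(S)=\alpha-\sum_{s\ge1}2^{-s-1}\mathrm{tail}_s(f)\in[\alpha/2,\alpha].$$
Let $\Psi_n$ be the maximum of $\Psi$ over free sets. Suppose, for a contradiction, that $\Psi_\infty=\limsup\Psi_n>0$. Fix $k$ and a small $\varepsilon>0$. Take a large $n$ and a free $S$ with $\Psi(S)\ge\Psi_\infty-\varepsilon$. Then
$$\alpha p^{-n}=\mathbb E_{A,v}f(A)f(A+vv^T)=\sum_\Phi|\hat f(\Phi)|^2\,\mathrm{bias}(\Phi).$$
The zero form contributes $\alpha^2$. Forms of rank above $r_0$ contribute at most $p^{-r_0/2}$ in absolute value. Hence some nondegenerate type $(E,Q)$, of dimension $1\le r\le r_0$, carries Fourier mass at least $\eta_0$. Here $r_0$ and $\eta_0>0$ depend only on $p$ and $\Psi_\infty$.

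If $\Phi=Q\circ L$ has this type, a uniformly random linear injection $\iota:E\to\mathbb F^n$ satisfies $L\iota=\mathrm{id}$ with probability at least $p^{-r^2}$. After a change of basis, we may therefore assume that $\mathbb F^n=\mathbb F^{n-r}\oplus E$ and that the forms
$$(v,e)\mapsto Q(v^T\ell+e),\qquad \ell\in E^{n-r},$$
carry mass at least $\eta=\eta_0p^{-r_0^2}$. Write a symmetric matrix in blocks as $(A,u,D)\in\mathcal X_{n-r}(E)\times\mathrm{Sym}_r$. The part of $f$ supported on these forms is
$$g(A,u,D)=\chi(\langle D,Q\rangle)\,\phi_c(A,u),\qquad \eta\le\|c\|^2\le1.$$

Take a packing for $c$ from Proposition 5. Choosing $\xi$ and $D$ uniformly, the maps $\sigma(B)=(\tau(B,\xi),D)$ form a $k$-packing $\mu$ of $\mathrm{Sym}_n=\mathcal X_n(0)$, of mass at least $1-\varepsilon$. Each $\sigma^{-1}(S)$ is free. Applying (1) to $1-f$ gives $\int\mathbb E(f\circ\sigma)\,d\mu\ge\alpha-\varepsilon$.

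The number $\mathrm{tail}_s(f)$ is the squared distance from $f$ to the span of the characters of rank below $s$. Restriction never increases rank, so
$$\int\mathrm{tail}_s(f\circ\sigma)\,d\mu\le\mathrm{tail}_s(f)\quad\text{for every }s.$$
In $g\circ\sigma$, the terms with non-spanning $\lambda$ have rank below $r$. The other terms have mean square at most $\varepsilon^2$, averaged over $\xi$. The triangle inequality therefore gives
$$\int\mathrm{tail}_r(f\circ\sigma)\,d\mu\le\Big(\sqrt{\mathrm{tail}_r(f)-\eta}+\varepsilon\Big)^2\le\mathrm{tail}_r(f)-\eta+3\varepsilon.$$
Consequently
$$\Psi_k\ge\int\Psi(\sigma^{-1}S)\,d\mu\ge\Psi_\infty+2^{-r_0-1}\eta-5\varepsilon.$$
Since $\varepsilon$ and $k$ are arbitrary, this contradicts the definition of $\Psi_\infty$. ∎

## 4. Three lemmas on packings

### An extremal principle

Fix $k$, and work either with sets over $F$ or with weights over $E$. Call a $k$-chart *good* for $a$ if $a_\tau^*=\emptyset$ (for sets) or $\|a_\tau^*\|\le1$ (for weights). Let $\mathrm{fail}(a)$ be 1 minus the largest mass of a packing by good charts.

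A parallel packing, (2) and Markov's inequality give $\mathrm{fail}(a)\le\min(1,C_k\|a\|^2)$, with $C_k$ independent of $n\geq k$. So the numbers
$$\theta_n=\sup_{\|a\|\neq0}\mathrm{fail}(a)/\|a\|$$
are bounded. Put $\theta=\limsup\theta_n$. Each proposition follows once we show $\theta=0$; for Proposition 5, apply this to $c/\varepsilon$.

Call a sequence $g$ of sets or weights *removable* if, for every $K$, there are $K$-packings of mass $1-o(1)$ with $\int\|g_\tau^*\|\,d\mu=o(1)$. For sets, $a-g$ means $a\setminus g$.

**Lemma 6.** If $\theta>0$, there is a sequence $a$ with $\|a\|\to\varrho\in(0,\infty)$ and $\mathrm{fail}(a)\to\theta\varrho$, such that $\liminf\|a-g\|\ge\varrho$ along every subsequence on which $g$ is removable.

*Proof.* Choose $a$ with $\mathrm{fail}(a)/\|a\|\to\theta$. The bound on $\mathrm{fail}$ keeps $\|a\|$ away from $0$ and $\infty$, so we may assume that it converges. For removable $g$, composition gives
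$$\mathrm{fail}(a)\le1-|\mu|+\int\mathrm{fail}(a_\tau^*)\,d\mu\le o(1)+\theta_K\int\|a_\tau^*\|\,d\mu\le o(1)+\theta_K\|a-g\|.$$
Let $n\to\infty$, and then let $K\to\infty$. ∎

### Packings from limit laws

In the next lemma we allow pairs $\tau=(x,M)$ with $M$ of any rank.

**Lemma 7.** Let the additive group $\mathcal X_k$ act linearly on a finite-dimensional real space $\mathcal D$, and let $\mathrm{val}:\mathcal D\to\mathbb C$ be linear. Let $d_n(x,M)\in\mathcal D$ satisfy $d_n(\tau(y),M)=y\cdot d_n(\tau)$.

Suppose that for each $s$, with $x,M_1,\dots,M_s$ independent and uniform, $(d_n(x,M_i))_{i\le s}$ converges in law to $(d_i)_{i\le s}$. Suppose that the $d_i$ have a common law $\gamma$, have equal values $\mathrm{val}(d_i)$, and are conditionally independent given this value.

Let $\gamma'$ be an invariant probability measure, absolutely continuous with respect to $\gamma$, under which $\mathrm{val}$ has the same law as under $\gamma$. Then, for every open $\mathcal U\subseteq\mathcal D$, there are $k$-packings of mass at least $\gamma'(\mathcal U)-o(1)$ whose charts satisfy $d_n(\tau)\in\mathcal U$.

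*Proof.* The law $\gamma$ is a limit of invariant laws, so it is invariant. Thus $w=d\gamma'/d\gamma$ is invariant, and $\mathbb E_\gamma[w\mid\mathrm{val}]=1$. Choose a bounded continuous $w'\ge0$ within $\eta$ of $w$ in $L^1(\gamma)$. By averaging over the group, take $w'$ invariant.

Put $\rho(x)=\mathbb E_Mw'(d_n(x,M))$. By Jensen's inequality,
$$\mathbb E|\rho-1|\le\mathbb E\Big|\frac1s\sum_{i\le s}w'(d_n(x,M_i))-1\Big|.$$
Letting $n\to\infty$ and then $s\to\infty$ gives $\limsup\mathbb E|\rho-1|\le\eta$.

Let $\mu$ have density $w'(d_n(x,M))$ with respect to uniform $(x,M)$. By invariance, the left side of (1) equals $\mathbb E\,\rho h$. By weak convergence, $\mu(d_n\in\mathcal U)\ge\gamma'(\mathcal U)-\eta-o(1)$.

Discard the pairs with $d_n\notin\mathcal U$. Discard those with $\operatorname{rank}M<k$, which have mass $o(1)$. Finally discard those whose image meets $\{\rho>1+\sqrt\eta\}$, which have mass at most $|\mathcal X_k|(\eta+\sqrt\eta)+o(1)$. Dividing by $1+\sqrt\eta$ gives a packing. Let $\eta\to0$ slowly. ∎

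### Packings from linear algebra

Let $m=\dim F$, and let $H\le F^n\times F^n$ have size $|F|^n$. Define $\pi_A:H\to F^n$ by $\pi_A(X,Y)=Y-AX$, and put
$$\kappa(A)=\dim\ker\pi_A=\operatorname{codim}\operatorname{im}\pi_A.$$
Call a $k$-chart *adapted* to $H$ if $MF^k\subseteq\operatorname{im}\pi_A$ and every $(X,Y)\in\pi_A^{-1}(MF^k)$ has $M^TX=0$.

**Lemma 8.** Every sequence of such spaces $H$ has a subsequence on which one of the following holds.

1. For uniform $A$, $\kappa(A)\to\infty$ in probability.
2. For every $k$, there are $k$-packings by adapted charts of mass $1-o(1)$.

*Proof.* Changing one row and the corresponding column of $A$ changes $\kappa$ by at most $2m$. By Efron–Stein, $\operatorname{Var}\kappa=O(n)$. If $\mathbb E\kappa\ge n^{2/3}$ infinitely often, we get the first alternative. So assume that $\kappa\le2n^{2/3}$ with probability $1-o(1)$.

Let $V_0$ consist of the $v\in\mathbb F^n$ such that $vf\in\operatorname{im}\pi_A$ for all $f\in F$, and $v^TX=0$ for all $(X,Y)\in\ker\pi_A$. Its codimension is at most $2m\kappa$. For $v,w\in V_0$, define $C_A(v,w)\in\mathrm{End}(F)$ by
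$$C_A(v,w)f=v^TX,\quad\text{where }\pi_A(X,Y)=wf.$$
This is well defined and bilinear. A matrix in an argument of $C_A$ will stand for all its columns. A chart with columns in $V_0$ and $C_A(M,M)=0$ is adapted.

Given $A$, run at most $s$ rounds of the following procedure. In round $i$, choose the $k$ columns of $M_i$ independently and uniformly from $V_{i-1}$. If they are linearly independent and $C_A(M_i,M_i)=0$, output $M_i$ and stop. Otherwise put
$$V_i=\{v\in V_{i-1}:C_A(v,M_i)=C_A(M_i,v)=0\}.$$
By Warning's theorem, for all but $o(1)$ of the matrices $A$, each round succeeds with conditional probability at least $p^{-2k^2m^2}-o(1)$. Let $P(A,M)$ be the probability of output $M$. We claim that
$$P(A',M)=P(A,M)\quad\text{for }A'=A+MBM^T. \tag{3}$$

Consider a history $M_1,\dots,M_i=M$ for $A$. Choose a linear $j:F^k\to H$ with $\pi_Aj(\xi)=M\xi$. Define $\mathcal N:H\to H$ by $\mathcal N(X,Y)=j(BM^TX)$. Then $\pi_{A'}=\pi_A(1-\mathcal N)$. Adaptedness gives $\mathcal N^2=0$ and $\mathcal N\ker\pi_A=0$. So the two maps have the same image, kernel and space $V_0$, and $\pi_{A'}(1+\mathcal N)=\pi_A$.

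The last identity shows that $C_{A'}(v,w)=C_A(v,w)$ whenever $C_A(M,w)=0$ or $C_A(v,M)=0$. For each $t\le i$ we have $C_A(M,M_t)=C_A(M_t,M)=0$. Hence $C_A(\cdot,M_t)$ and $C_A(M_t,\cdot)$ are unchanged on passing to $A'$. The same history therefore occurs for $A'$, with the same probability. Exchanging $A$ and $A'$ proves (3).

Give $(A,u,M)$ mass $P(A,M)/|\mathcal X_n|$. By (3), the left side of (1) is
$$\mathbb E_{A,u}\Big[h(A,u)\sum_MP(A,M)\Big]\le\mathbb Eh.$$
So this is a packing. Its mass tends to 1 if $s\to\infty$ slowly. ∎

## 5. Proof of Proposition 4

Put $N=|F|^n$. Call a sequence of sets of size $O(N)$ in $F^n\times F^n$ *spread* if the following hold uniformly.

* **(S1)** For each subspace $0\ne F'\ne F$, every coset of $F'^n\times F'^n$ contains $o(|F'|^n)$ of its points.
* **(S2)** Every affine subspace of size $N$ contains $o(N)$ of its points.

**Lemma 9.** Suppose that $\Sigma$ is spread and $|\Sigma|/N\to\nu$. For uniform $(A,u,M)$, the counts
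$$d(\lambda,\xi)=\#\{(X,Y)\in\Sigma:M^TX=\lambda,\ Y=AX+u+M\xi\}\qquad(\lambda,\xi\in F^k)$$
converge to independent Poisson variables of mean $\nu|F|^{-k}$.

*Proof.* Identify $F$ with $\mathbb F^m$, and view $z=(X,Y)$ as a $2n\times m$ matrix. Every spread $\Omega$ has three properties.

(a) If $P$ is an $m\times t$ matrix of rank $t$, the fibres of $z\mapsto zP$ on $\Omega$ have size $O(Np^{-nt})$. If $0<t<m$, they have size $o(Np^{-nt})$, by (S1).

(b) For $0\neq a\in\mathbb F^m$, the fibres of $z\mapsto Xa$ have size $o(N)$. This follows from (a) if $m>1$, and from (S2) if $m=1$.

(c) $\mathrm{En}(\Omega)=o(N^3)$, by (BSGR).

We first show that, for arbitrary subsets $\Omega_1,\dots,\Omega_s$ of $\Omega$,
$$\sum_{z_i\in\Omega_i\text{ distinct}}\Pr_{A,u}[Y_i=AX_i+u\text{ for all }i]=\prod_i\frac{|\Omega_i|}N+o(1). \tag{4}$$
Put $h=m(s-1)$. Let $\mathbf X,\mathbf Y$ be the upper and lower halves of the $2n\times h$ matrix $(z_2-z_1\mid\dots\mid z_s-z_1)$. The probability in (4) is $N^{-1}\Pr[A\mathbf X=\mathbf Y]$.

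*Dependent tuples.* Let
$$J=\Big\{(a_i)\in(\mathbb F^m)^s:\sum a_i=0,\ \sum z_ia_i=0\Big\}.$$
If $A\mathbf X=\mathbf Y$ is solvable, then $\operatorname{rank}\mathbf X=h-\dim J$. So the probability is $O(N^{-s}p^{n\dim J})$. We show that a given $J\ne0$ arises from only $o(N^sp^{-n\dim J})$ tuples of distinct points.

Choose a minimal $I\subseteq[s]$ such that the space $J_I$ of relations supported on $I$ is nonzero. By minimality, $J_I$ injects into each coordinate in $I$. If $\dim J_I<m$, then (a) gives $o(N^{|I|}p^{-n\dim J_I})$ choices for $(z_i)_{i\in I}$.

If $\dim J_I=m$, then $\sum_{i\in I}z_i\Theta_i=0$ for invertible matrices $\Theta_i$ with $\sum\Theta_i=0$. Distinctness forces $|I|\ge3$. After fixing all but three of the points, Cauchy–Schwarz bounds the number of solutions by $(|\Omega|\,\mathrm{En}(\Omega))^{1/2}=o(N^2)$. So the same estimate holds.

Choose the points outside $I$ one at a time, using the $O$-bound in (a). This gives the required count. Thus tuples with $J\ne0$ contribute $o(1)$.

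*The main term.* When $\mathbf X$ has rank $h$,
$$\Pr[A\mathbf X=\mathbf Y]=p^{-nh+\binom h2}\,1[\mathbf X^T\mathbf Y\text{ is symmetric}]=p^{-nh}\sum_\beta\chi(\operatorname{tr}\beta\mathbf X^T\mathbf Y),$$
where $\beta$ runs over the alternating $h\times h$ matrices. By (b), only $o(N^s)$ tuples have $\operatorname{rank}\mathbf X<h$. So we may use the last expression for all tuples, changing (4) by $o(1)$. The term $\beta=0$ gives the right side of (4).

For $\beta\ne0$, write the exponent as $\sum_{i,j}\operatorname{tr}(\beta_{ij}X_j^TY_i)$. The block matrix $(\beta_{ij})$ is nonzero and alternating, and each block row sums to zero. Hence some $\beta_{ij}$ with $i\ne j$ has rank $t\ge1$. Fix all points except $z_i$ and $z_j$. What remains has the form
$$\sum_{z,z'\in\Omega}f(z)f'(z')\chi\big([zP,z'P']\big),\qquad |f|,|f'|\le1,$$
where $\beta_{ij}=PP'^T$ and $[\cdot,\cdot]$ is a nondegenerate pairing on $2n\times t$ matrices.

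The matrix $\chi([\cdot,\cdot])$ has operator norm $p^{nt}$. If $t<m$, the push-forwards of $f$ and $f'$ have squared $\ell^2$ norm $o(N^2p^{-nt})$ by (a), so the sum is $o(N^2)$. If $t=m$, two applications of Cauchy–Schwarz bound its fourth power by
$$|\Omega|^4\sum_{z_1,z_2,z_1',z_2'\in\Omega}\chi\big([(z_1-z_2)P,(z_1'-z_2')P']\big)\le|\Omega|^4N\,\mathrm{En}(\Omega)=o(N^8).$$
This proves (4).

Now put $\Omega_{\lambda,\xi}=\{(X,Y-M\xi):(X,Y)\in\Sigma,\ M^TX=\lambda\}$. By (b), $M^TX$ and $M^TX'$ are independent and uniform for all but $o(N^2)$ pairs of points of $\Sigma$. By Chebyshev's inequality, $|\Omega_{\lambda,\xi}|/N\to\nu|F|^{-k}$ in probability.

For $\xi\ne\xi'$, the vector $M(\xi-\xi')$ is uniform in $F'^n$ for some $F'\ne0$. So (S1) and (S2) show that the pairwise overlaps of these sets have expected size $o(N)$. Their union is spread, since it lies in boundedly many translates of $\Sigma$.

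Condition on a typical $M$ and delete the overlaps. This changes the counts with probability $o(1)$. By (4), all mixed factorial moments converge to those of independent Poisson variables. ∎

*Proof of Proposition 4.* Induct on $m=\dim F$. Suppose $\theta>0$, and take $\Sigma$ from Lemma 6. Since $\|\Sigma\setminus\Gamma\|^2=\|\Sigma\|^2-\|\Gamma\|^2$, every removable $\Gamma\subseteq\Sigma$ has size $o(N)$.

Suppose $\Gamma$ lies in a coset of a subspace $H$ of size $N$. We claim that it is removable along a subsequence. In case 1 of Lemma 8, use a parallel $K$-packing. Given $A$, the event $\Gamma_\tau\ne\emptyset$ confines $u$ to a coset of $\operatorname{im}\pi_A+MF^K$. It therefore has probability at most $p^{Km-\kappa(A)}$. In case 2, use adapted $(K+m)$-charts. On such a chart, all points of $\Gamma_\tau$ have the same first coordinate $\lambda$. Compose with a parallel $K$-packing whose matrix $M'$ satisfies $M'^T\lambda=0$. This proves the claim, so $\Sigma$ satisfies (S2).

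Next fix $\delta>0$ and $0\ne F'\ne F$. Let $\Gamma$ be the part of $\Sigma$ in those cosets of $F'^n\times F'^n$ that contain at least $\delta|F'|^n$ points of $\Sigma$. Its image over $F/F'$ has bounded norm. A spanning column still spans in the quotient, so induction and lifting show that $\Gamma$ is removable. Letting $\delta\to0$ slowly, we obtain a spread $\Sigma'\subseteq\Sigma$ with $|\Sigma\setminus\Sigma'|=o(N)$.

Apply Lemma 7 to the counts $d$ of $\Sigma'$, with $\nu=\varrho^2$ and
$$((B,\xi_0)\cdot d)(\lambda,\xi)=d(\lambda,\xi+\xi_0+B\lambda),\qquad\mathrm{val}(d)=\sum_\lambda d(\lambda,0).$$
To check conditional independence, apply Lemma 9 to $(M_1\mid\dots\mid M_s)$. The counts with $\xi\ne0$ for different $M_i$ are sums of disjoint collections of the limiting Poisson variables. Given $\mathrm{val}$, the counts with $\xi=0$ come from that many points with independent uniform labels $(\lambda_1,\dots,\lambda_s)$.

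Under $\gamma'$, let the $d(0,\xi)$ be independent Poisson variables of mean $\nu$, and let all other counts be zero. This law is invariant and absolutely continuous with respect to $\gamma$. Under both laws, $\mathrm{val}$ is Poisson with mean $\nu$.

Take $\mathcal U=\{d:|d(\lambda,\xi)|<1\text{ whenever }\lambda\ne0\}$. We obtain packings of mass $1-o(1)$ that are good for $\Sigma'$. By (2), the deleted points affect charts of total mass $o(1)$. Thus $\mathrm{fail}(\Sigma)\to0$, a contradiction. ∎

We will need a simultaneous version.

**(Sim)** Given finitely many lifting maps $\Pi_i$ onto nonzero quotients, and sets $\Sigma_i$ of bounded norm over those quotients, there are $K$-packings of mass $1-o(1)$ on which every $(\Sigma_i)^*_{\Pi_i\tau}$ is empty.

To prove this, induct on the number of sets and fix $\varepsilon$. Lift a $K'$-packing for $\Sigma_1$. By (2), after discarding mass $\varepsilon$, the other restricted sets have norms bounded independently of $K'$. If $K'$ was chosen large enough, the induction hypothesis applies inside each remaining chart. Composition preserves the conclusion for $\Sigma_1$.

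## 6. The value distribution of weighted quadratic sums

Now put $N=|E|^n$. A subspace is *isotropic* if the relevant bilinear form vanishes identically on it. For $z=(X,Y)\in E^{2n}$, define
$$W(z)c(\ell)=\chi(b(Y,\ell))\,c(\ell+X),\qquad\tilde c(z)=\langle W(z)c,c\rangle.$$
These unitary operators satisfy $W(z)W(z')=\chi(b(Y',X))W(z+z')$. Their commutators are given by the symplectic form $\omega(z,z')=b(Y',X)-b(Y,X')$.

Suppose $H\le E^{2n}$ is nondegenerate for $\omega$. By Stone–von Neumann, the $W(z)$ with $z\in H$ act on a tensor factor of dimension $|H|^{1/2}$ and form an orthogonal basis of its operators. Parseval's identity for the partial trace of $c\otimes\bar c$ gives
$$\sum_{z\in H}|\tilde c(z)|^2=|H|^{1/2}\sum_j\varsigma_j^4\le|H|^{1/2}\|c\|^4. \tag{5}$$
Here the $\varsigma_j$ are the singular values of $c$ for that factorization. When $E=E'\perp E''$ and $H=E'^{2n}$, they are the singular values of $c$ as an $E'^n\times E''^n$ matrix.

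Parseval's identity for the rank-one operators of $c$ and $W(z)c$ also gives
$$\sum_w|\tilde c(w)|^2\chi(\omega(z,w))=N|\tilde c(z)|^2. \tag{6}$$

For isotropic $R\le E$, the map $W$ is a representation of $R^{2n}$. Let $P_{R,\psi}$ be the projection onto the eigenspace of its character $\psi$. A *stabilizer state* is a unit common eigenvector of the $W(z)$, $z\in H$, for some $\omega$-isotropic $H$ of size $N$. Point masses are examples.

Call a bounded sequence of weights *diffuse* if it satisfies the following.

* **(D1)** For each isotropic $R\ne0$, $\max_\psi\|P_{R,\psi}c\|^2=o(|R|^{-n})$.
* **(D2)** For each nontrivial splitting $E=E'\perp E''$, the largest singular value of $c$ is $o(1)$.
* **(D3)** $\langle c,g\rangle=o(1)$, uniformly over stabilizer states $g$.

**Lemma 10.** A diffuse sequence satisfies $\sum_z|\tilde c(z)|^3=o(N)$.

*Proof.* Suppose not. Pass to a subsequence and normalize $\|c\|=1$. Then $P=|\tilde c|^2$ satisfies $P\le1$ and $\sum P=N$, and Hölder's inequality gives $\sum P^3\gg N$. By (6),
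$$\sum_{z,w}P(z)P(w)P(z+w)=N\sum P^3\gg N^2.$$
Terms with a factor below $\eta$ contribute at most $3\eta N^2$. For a small fixed $\eta$, the set $\{P\ge\eta\}$ therefore has size $O(N)$ and contains $\gg N^2$ triples $z,w,z+w$. By Cauchy–Schwarz, its energy is $\gg N^3$. By (BSGR), a coset of some subspace $H_0$ of size $N$ has $P$-mass $\gg N$.

By (6), $P$ has nonnegative Fourier transform. Hence every subspace has at least as much $P$-mass as each of its cosets. Write $H_0=H_1\oplus H_2$, where $H_2$ is the radical of $\omega$ on $H_0$. By (5),
$$N\ll P(H_0)\le|H_2|\,P(H_1)\le N|H_1|^{-1/2}.$$
So $|H_1|=O(1)$ and $P(H_2)\gg N$.

Extend $H_2$ to an isotropic $H$ of size $N$. The $N$ operators $W(z)$, $z\in H$, are mutually orthogonal and diagonal in a common orthonormal basis $(g_j)$. Parseval's identity gives $P(H)=N\sum_j|\langle c,g_j\rangle|^4$. This contradicts (D3). ∎

Fix signs $s_1,\dots,s_t$. Let $L_i=(E,s_iQ)$, and let $c_i$ be $c$ if $s_i=1$ and $\bar c$ otherwise. For isotropic $T\le L_1\perp\dots\perp L_t$, put
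$$m(T)=\sum_{(\ell_1,\dots,\ell_t)\in T^n}\prod_ic_i(\ell_i).$$
Call $T$ a *pairing* if it is a direct sum of graphs of linear bijections $L_i\to L_j$, over the pairs of a perfect matching of $[t]$.

**Lemma 11.** If $c$ is diffuse, then $m(T)=O(1)$, and $m(T)=o(1)$ unless $T$ is a pairing.

*Proof.* Use the operators $W$ of the orthogonal sum. Let $P_T$ be the projection onto the vectors fixed by $W(T^{2n})$, and put
$$\Lambda(T)=|T|^n\|P_T(c_1\otimes\dots\otimes c_t)\|^2=|T|^{-n}\sum_{z\in T^{2n}}\prod_i\tilde c_i(z_i).$$
The indicator of $T^n$ is a fixed vector, so $|m(T)|^2\le\Lambda(T)$.

Let $U$ and $T_0$ be the image and kernel of the projection $T\to L_t$. Regard $T_0$ as a subspace of the first $t-1$ summands. We claim that
$$\Lambda(T)\le O(1)\Lambda(T_0),\qquad\text{and}\qquad\Lambda(T)\le o(1)\Lambda(T_0)\ \text{ if }0\ne U\ne L_t. \tag{7}$$
Choose a linear $\Theta$ with $(\Theta e,e)\in T$ for $e\in U$. Isotropy of $T$ shows that $\Theta U\perp T_0$ and that $\Theta$ negates the bilinear form. The vector $h=|T_0|^{n/2}P_{T_0}(c_1\otimes\dots\otimes c_{t-1})$ has $\|h\|^2=\Lambda(T_0)$, and
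$$\Lambda(T)=|U|^{-n}\sum_{z\in U^{2n}}\tilde h(\Theta z)\,\tilde c_t(z).$$
Write $U=R\perp U_1$, where $R$ is the radical of $U$. Let $c_\psi=P_{R,\psi}c_t$. Let $h_\psi$ be the component of $h$ on which $W(\Theta z)$ acts by $\bar\psi(z)$ for $z\in R^{2n}$. The operators coming from $U_1$ preserve these eigenspaces. Summing over $R^{2n}$ first gives
$$\Lambda(T)=|R|^n\sum_\psi|U_1|^{-n}\sum_{z\in U_1^{2n}}\tilde h_\psi(\Theta z)\,\tilde c_\psi(z).$$
Both $U_1$ and $\Theta U_1$ are nondegenerate. By Cauchy–Schwarz and (5),
$$\Lambda(T)\le|R|^n\sum_\psi\|h_\psi\|^2\|c_\psi\|^2.$$
If $R\ne0$, this is $o(1)\|h\|^2$ by (D1). If $R=0$, it is $O(1)\|h\|^2$. If moreover $0\ne U\ne L_t$, then (D2) and the equality in (5) improve this to $o(1)\|h\|^2$. This proves (7), and hence $m(T)=O(1)$.

For the second assertion, induct on $t$. If $T=0$ and $t>0$, then $m(T)=\prod c_i(0)=o(1)$ by (D3). Otherwise choose a minimal $I$ for which $T_I=T\cap\bigoplus_{i\in I}L_i$ is nonzero. By (7), $\Lambda(T)=O(\Lambda(T_I))$.

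By minimality, $T_I$ injects into each $L_i$ with $i\in I$. If one of these maps is not onto, (7) gives $\Lambda(T_I)=o(1)$. So suppose that all are bijective. Then $|I|\ne1$, because $L_i$ is nondegenerate. If $|I|\ge3$, Hölder's inequality and Lemma 10 give $\Lambda(T_I)=o(1)$. If $|I|=2$, then $T_I$ is its own orthogonal complement in those two summands. Hence $T=T_I\oplus T_{[t]\setminus I}$, the sum $m(T)$ factorizes, and induction applies. ∎

**Lemma 12.** Let $c$ be diffuse, and suppose that $\sum|c|^2$ and $\sum c^2$ converge. Let $Z$ be the centred complex Gaussian variable with $\mathbb E|Z|^2=\lim\sum|c|^2$, and with $\mathbb EZ^2$ equal to $\lim\sum c^2$ if $p=2$ and to $0$ otherwise. For uniform $(A,u,M)$, the values $\phi_c(A,u+M\xi)$, $\xi\in E^k$, converge to independent copies of $Z$.

*Proof.* Expand a mixed moment at $\xi_1,\dots,\xi_t$, using the signs $s_i$ to record conjugation. Averaging over $A$, $u$ and $M$ leaves the sum of $\prod c_i(\ell_i)$ over $\bigcup_{T\in\mathcal T}T^n$. Here $\mathcal T$ is the family of subspaces all of whose vectors $(e_i)$ satisfy
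$$\sum_is_iQ(e_i)=0,\qquad\sum_is_ie_i=0,\qquad\sum_is_ib(\xi_{i,j},e_i)=0\quad(j\le k).$$
These subspaces are isotropic. By inclusion–exclusion, the moment is $\sum_{T\in\mathcal T}a_Tm(T)$. The coefficients are independent of $n$, and $a_T=1$ for maximal $T$. By Lemma 11, only pairings survive, and they are maximal.

For a pairing in $\mathcal T$, the second condition forces $e_j=-s_is_je_i$ on each matched pair. The third then says that $\xi_i=\xi_j$. The first says that $s_i=-s_j$ or $p=2$. A pair with opposite signs contributes $\sum|c|^2$. When $p=2$, a pair with equal signs contributes $\sum c^2$ or its conjugate. This is Wick's formula for independent copies of $Z$. ∎

## 7. Proof of Proposition 5

Induct on $r=\dim E$. Suppose $\theta>0$, and take $c$ from Lemma 6. Then $\langle c,g\rangle\to0$ for every removable sequence of unit weights $g$. Otherwise, subtracting $\langle c,g\rangle g$ would contradict that lemma.

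**Step 1: $c$ satisfies (D2).** Let $E=E'\perp E''$ be a nontrivial splitting, and let $g=g'\otimes g''$ with $\|g'\|=\|g''\|=1$. Then $g_\tau=g'_{\tau'}\otimes g''_{\tau''}$, where $\tau'$ and $\tau''$ are the projected charts. Hence
$$\|g_\tau^*\|\le\|(g'_{\tau'})^*\|\,\|g''_{\tau''}\|.$$
Lift the packings given by induction for $g'$, and apply (2) to $g''$. This shows that $g$ is removable, which proves (D2).

**Step 2: $c$ satisfies (D3).** Let $g$ be a stabilizer state, with $W(z)g=\zeta(z)g$ for $z\in H$. Suppose that $z=(X,Y)\in H$ satisfies $Y-AX=M\xi$ and $M^TX=0$. Substituting $\ell+X$ for $\ell$ in the definition of $g_\tau$ shows that
$$g_\tau(\lambda)\ne0\ \Longrightarrow\ \zeta(z)\chi\big(Q_A(X)+b(u,X)\big)=\chi(b(\xi,\lambda)). \tag{8}$$
Apply Lemma 8 with $F=E$.

In case 1, use a parallel $K$-packing and take $\xi=0$. For $g_\tau$ to be nonzero, (8) imposes at least $\kappa(A)-Kr$ independent affine conditions on $u$. Thus $g_\tau=0$ with probability $1-o(1)$. By (2) and Cauchy–Schwarz, $\int\|g_\tau\|\,d\mu=o(1)$.

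In case 2, use adapted $(K+r)$-charts. Every $\xi$ occurs in (8), so $g_\tau$ is supported on at most one $\lambda$. Compose with a parallel $K$-packing satisfying $M'^T\lambda=0$.

So every sequence of stabilizer states has a removable subsequence, which proves (D3).

**Step 3: $c$ is close to a diffuse sequence.** Fix $\delta>0$. Let $c'$ be the nearest point to $c$ in the convex set defined by
$$\|P_{R,\psi}c'\|^2\le\delta|R|^{-n}\quad\text{for all isotropic }R\ne0\text{ and all }\psi.$$
Put $g=c-c'$. This convex set has $0$ in its interior. Hence $\|c\|^2\ge\|c'\|^2+\|g\|^2$, and Lagrange multipliers give
$$g=\sum_Rg_R,\qquad g_R=\sum_\psi t_{R,\psi}P_{R,\psi}c',$$
where only active constraints occur. For each $R$, at most $\|c\|^2|R|^n/\delta$ constraints are active. We show that $g$ is removable.

Put $F_R=E/R^\perp$, which $b$ identifies with the dual of $R$. Label the characters of $R^{2n}$ by $(X,Y)\in F_R^n\times F_R^n$, via
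$$\psi(X',Y')=\chi\big(b(Y',X)-b(Y,X')\big).$$
The active labels form a set $\Sigma_R$ of bounded norm.

On $R$, the form $Q$ is zero if $p$ is odd and linear if $p=2$. Write $Q|_R=b(e_R,\cdot)$ with $e_R\in F_R$, and use the lifting map
$$\Pi_R(A,u)=(A,\bar u+\mathrm{diag}(A)e_R).$$

An eigenvector $h$ with label $(X,Y)$ is supported on $\{\ell:\bar\ell=X\}$. It satisfies $h(\ell+X')=\chi(-b(Y,X'))h(\ell)$ for $X'\in R^n$. Translation by $X'$ therefore multiplies each summand defining $h_\tau$ by
$$\chi\big(b(AX+\bar u+\mathrm{diag}(A)e_R-Y,\ X')\big).$$
If $h_\tau(\lambda)\ne0$, this factor must equal 1 whenever $M^TX'=0$. Hence
$$\bar\lambda=M^TX,\qquad Y=AX+\bar u+\mathrm{diag}(A)e_R+M\xi\quad\text{for some }\xi.$$
If $\lambda$ spans, then so does $\bar\lambda$. Consequently $(\Sigma_R)^*_{\Pi_R\tau}=\emptyset$ implies $(g_R)^*_\tau=0$. By (Sim), $g$ is removable.

Lemma 6 now gives $\liminf\|c'\|\ge\lim\|c\|$, so $\|g\|\to0$. Letting $\delta\to0$ slowly, we obtain $c'$ satisfying (D1) with $\|c-c'\|=o(1)$. It inherits (D2) and (D3) from $c$, so it is diffuse.

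**Step 4: the packing.** Pass to a subsequence on which Lemma 12 applies to $c'$. In Lemma 7, take $d_n(\tau)=c'_\tau$. The element $(B,\xi)$ acts by multiplying coordinate $\lambda$ by $\chi(Q_B(\lambda)+b(\xi,\lambda))$. Put $\mathrm{val}(d)=\sum_\lambda d(\lambda)$, so that $\mathrm{val}(c'_\tau)=\phi_{c'}(A,u)$.

By Fourier inversion,
$$c'_\tau(\lambda)=|E|^{-k}\sum_\xi\phi_{c'}(A,u+M\xi)\,\chi(-b(\xi,\lambda)).$$
Lemma 12, applied to $(M_1\mid\dots\mid M_s)$, gives the required conditional independence, because different charts share only the value at $\xi=0$.

Under the limit law $\gamma$, the coordinates are independent copies of $|E|^{-k/2}Z$. Indeed, the normalized Fourier transform is unitary, $Z$ is rotation invariant for odd $p$, and the transform is real for $p=2$.

Let $\gamma'$ be the law of $(t_\lambda Z_\lambda)_\lambda$, where the $Z_\lambda$ are independent copies of $Z$, all $t_\lambda>0$, and $\sum t_\lambda^2=1$. This law is invariant. It is absolutely continuous with respect to $\gamma$, since both are Gaussian with the same support. Under both laws, $\mathrm{val}$ is distributed as $Z$.

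Take $\mathcal U=\{d:\|d^*\|<1/2\}$. Since $\lambda=0$ does not span, $\gamma'(\mathcal U)\to1$ as $t_0\to1$. Lemma 7 therefore gives packings of mass $1-o(1)$ on which $\|(c'_\tau)^*\|<1/2$. By (2), the charts with $\|(c-c')_\tau\|>1/2$ have total mass $o(1)$.

Thus $\mathrm{fail}(c)\to0$, contradicting Lemma 6. This proves Proposition 5, and with it Theorem 1. ∎
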